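\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\mathfrak p}
\newcommand{\D}{\mathfrak D}
\newcommand{\A}{\mathbb A}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Nm}{\mathrm N}
\begin{document}
\title{A prime geodesic theorem for totally geodesic submanifolds of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $M$ be a hyperbolic orbifold of finite volume and dimension $n\geq4$. We prove that $M$ contains $(c+o(1))X^{(n-1)/2}$ totally geodesic surfaces of area less than $X$, where $c>0$ exactly when $M$ is arithmetic of simplest type. For such $M$, congruence or not, we count the totally geodesic submanifolds of every dimension. The main step is to show that almost every totally geodesic submanifold of the congruence closure of $M$ has connected preimage in $M$.
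\end{abstract}
\maketitle

\section{Introduction}
Let $M=\Gamma\backslash\mathbb H^n$ have finite volume. By the prime geodesic theorem, the number of primitive closed geodesics shorter than $X$ is asymptotic to $e^{(n-1)X}/((n-1)X)$ \cite{GW}. For $2\leq m<n$, let $\xi_m(X)$ be the number of immersed totally geodesic $m$-dimensional submanifolds of volume less than $X$. That is, $\xi_m(X)$ counts the $\Gamma$-orbits of $m$-planes whose quotient by their stabilizer has volume less than $X$. Torsion is allowed throughout.

Jung \cite{Jung} posed the problem of finding a prime geodesic theorem for $\xi_2$. Following a suggestion of Sarnak, he obtained $\xi_2(X)\sim cX$ for a family of Bianchi orbifolds, and Lee \cite{Lee} treated a further one. Both use explicit lists of Fuchsian subgroups. For general $M$ there are polynomial upper bounds \cite{MO,LO}, and a non-arithmetic $M$ has only finitely many maximal totally geodesic submanifolds \cite{BFMS,MM}. We solve the problem for every $M$ of dimension at least $4$.

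\begin{theorem}\label{main}
Let $M$ be a hyperbolic orbifold of finite volume and dimension $n\geq4$, and let $2\leq m<n$.
\begin{enumerate}
\item If $M$ is arithmetic of simplest type, then there is $c_m(M)>0$ such that
\[
\xi_m(X)\sim c_m(M)\,X^{(n-m+1)/m}.
\]
\item If $M$ is not arithmetic of simplest type and $m$ is even, then $\xi_m(X)=O(X^{(n-m+3/4)/m})$.
\end{enumerate}
In particular $\xi_2(X)/X^{(n-1)/2}$ always converges, and its limit is positive if and only if $M$ is arithmetic of simplest type.
\end{theorem}

The volume of a submanifold in a congruence orbifold is given by a mass formula. Lattices of simplest type also have many non-congruence subgroups, and there no such formula applies. We overcome this with an analogue of Hilbert's irreducibility theorem. Let $\bar\Gamma$ be the smallest congruence lattice containing $\Gamma$, and put $\bar M=\bar\Gamma\backslash\mathbb H^n$.

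\begin{theorem}\label{irr}
Let $M$ be arithmetic of simplest type, with $n\geq4$ and $2\leq m<n$. Among the $m$-dimensional totally geodesic submanifolds of $\bar M$ of volume less than $X$, the proportion with connected preimage in $M$ tends to $1$ as $X\to\infty$.
\end{theorem}

\begin{remark}
It follows that a finite cover of $\bar M$ is a congruence cover as soon as a positive proportion of the totally geodesic surfaces lift to it.
\end{remark}
\begin{remark}
We have $c_m(M)=[\bar\Gamma:\Gamma]^{-(n-m+1)/m}c_m(\bar M)$, and $c_m(\bar M)$ is the volume of $\bar M$ times an adelic integral over a Grassmannian (Proposition \ref{cong}). For a Bianchi group, the Euler factor of this expression at a good prime is the factor $1-(\chi(p)^2+\chi(p))p^{-2}+p^{-3}$ of \cite{Jung}.
\end{remark}
\begin{remark}
For $n=3$ we prove (1) only for congruence lattices, and otherwise only its order of magnitude. We do not treat odd $m$ when $M$ is not of simplest type.
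\end{remark}

In \S3 we unfold the count for congruence lattices to a count of rational points on a Grassmannian. The core of the paper is \S4. There we consider closed geodesics obtained by composing two point reflections. For almost all of them, the Hecke translates along the geodesic's own torus meet every conjugacy class of a given finite quotient of the congruence kernel, up to a central factor of order $2$. A second moment computation shows that almost every surface contains such a geodesic, and Jordan's lemma on conjugacy classes then gives Theorem \ref{irr}. In \S5 we bound the submanifolds defined over larger fields, whose existence was observed in \cite{BBKS}.

The independence of the Hecke translates of a non-congruence subgroup is an idea of Serre, Thompson and Berger for the modular group \cite{Th,Ber}. Our second moment is in the spirit of \cite{GS}.

\section{Preliminaries}
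Put $N=n+1$, $r=m+1$ and $\alpha=N/m$. We use without comment strong and weak approximation, the Hasse principle, and the Tamagawa numbers of $\Spin$ and $\SO$; see \cite{PlR,Weil}.

\subsection{Arithmetic lattices}
Let $k$ be a totally real field with integers $O$, adeles $\A$, and a distinguished real place $\nu_0$. We write $q$ for the norm of a prime $\p$. Let $(\mathcal A,*)$ be a central simple $k$-algebra of degree $N$ with orthogonal involution. Assume that $*$ is adjoint to a form of signature $(n,1)$ at $\nu_0$ and to a definite form at the other real places. Put $G=\Spin(\mathcal A,*)$.

A lattice commensurable with the image of $G(O)$ is of \emph{simplest type} if $\mathcal A=\mathrm{End}(V)$ for a quadratic space $(V,f)$ over $k$, and \emph{quaternionic} otherwise. In the second case $V$ denotes the quadratic space over a splitting field. For $n\geq4$ the only other arithmetic lattices are the trialitarian ones, with $n=7$ \cite{BBKS}. An arithmetic $3$-orbifold containing a totally geodesic surface is of simplest type \cite[\S\S9.5, 10.2]{MR}.

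Let $K=\prod K_\p\subset G(\A_f)$ be compact open, with $\Gamma_0=G(k)\cap K$ neat. Since $\Gamma$ acts on $G$ by $k$-automorphisms, there are arbitrarily small such $K$ normalized by $\Gamma$. We call $\Gamma$ \emph{congruence} if it contains some $\Gamma_0$. Passing to a subgroup of index $I$ replaces each submanifold by between $1$ and $I$ others, and multiplies volumes by between $1$ and $I$. So it does not affect power bounds for $\xi_m$.

Fix a $K$-stable lattice $\Lambda\subset V$. In the quaternionic case we fix an order of $\mathcal A$, which defines $\Lambda_\p$ for almost all $\p$. Outside a finite set of \emph{bad} primes, $\p$ is odd, $\Lambda_\p$ is self-dual, and $K_\p=\Spin(\Lambda_\p)$. We enlarge the bad set when convenient.

The reductive subgroups $J$ that occur below carry at each place the Haar measure defined by the form $\frac12\mathrm{tr}(YY')$ on their Lie algebra. The product of these measures is the Tamagawa measure, up to a constant depending on $k$ and $\dim J$. Fix a lattice $\mathfrak g\subset\mathrm{Lie}\,G$ equal to $\mathfrak{so}(\Lambda_\p)$ at good primes, and put
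\[
h_\p(J)=\vol(\mathfrak g_\p\cap\mathrm{Lie}\,J)^{-1},\qquad h(J)=\prod_\p h_\p(J).
\]

\subsection{Classification}
The following is essentially contained in \cite{BBKS}.
\begin{lemma}\label{class}
Let $S$ be an $m$-dimensional totally geodesic submanifold of finite volume, coming from a real subspace $W_1$ of signature $(m,1)$.

If $\Gamma$ is of simplest type or quaternionic, the Galois conjugates of the projection onto $W_1$ are mutually orthogonal idempotents. Their span is defined over $k$, and its $k$-points form a totally real field $k'\subset\mathcal A$. If $m$ is even, then $\Gamma$ is not trialitarian, and $k'\neq k$ when $\Gamma$ is quaternionic.
\end{lemma}
\begin{proof}
The Zariski closure of the stabilizer of $W_1$ in $\Gamma_0$ is defined over $k$. By Borel's density theorem it has $\Spin(W_1)$ as a normal subgroup. The $\mathrm{Aut}(\mathbb C/k)$-conjugates of $\Spin(W_1)$ are then normal too, and finite in number. So each conjugate of $W_1$ is $\Spin(W_1)$-invariant, and hence equals $W_1$ or is orthogonal to it. This gives $k'$. It is totally real because at each real place it acts by self-adjoint operators on a definite space, and possibly by scalars on $W_1$.

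Let $m$ be even. An idempotent of odd rank $r$ exists in $\mathcal A$ only if $\mathcal A$ is split. In the trialitarian case, some conjugate of the simple group $\Spin(W_1)$ acts on $V$ as a sum of spin representations. But it equals $\Spin(W_1)$ or commutes with it, so it has nonzero fixed vectors, a contradiction.
\end{proof}
As in \cite{BBKS}, we call $S$ a \emph{subform} submanifold when $k'=k$.

\subsection{Rational subspaces}
From here to the end of \S4, $\Gamma$ is of simplest type. Put $e=[k:\mathbb Q]$ and fix a Euclidean norm on $V\otimes_{\mathbb Q}\mathbb R$. For a subspace $Z\subset V$ of dimension $j$, with $0<j<N$, let $H(Z)$ be the covolume of $Z\cap\Lambda$. Then $H(Z)\asymp H(Z^\perp)$, and there are $\asymp T^N$ subspaces with $H\leq T$ \cite{FMT}. Densities of sets of subspaces refer to this ordering.

Call $Z$ \emph{$B$-round} if it is spanned by vectors of $\Lambda$ of length at most $BH(Z)^{1/(je)}$. For good $\p$, let $\kappa_\p(Z)$ be the corank of $f$ on $Z\cap\Lambda$ modulo $\p$. For nondegenerate $Z$ put
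\[
\gamma(Z)=\prod_{\kappa_\p=1}(1+q^{-1})\prod_{\kappa_\p\geq2}2 .
\]
\begin{lemma}\label{sieve}
\begin{enumerate}
\item The upper density of the subspaces that are not $B$-round tends to $0$ as $B\to\infty$.
\item A set of subspaces has density zero if and only if the $j$-tuples spanning its members have density zero in large balls of $\Lambda^j$.
\item Every power of $\gamma$ has bounded mean. For each $\epsilon>0$, the upper density of the $Z$ for which the primes with $q>Q$ contribute more than $1+\epsilon$ to $\gamma(Z)$ tends to $0$ as $Q\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $z_1,\dots,z_j\in Z\cap\Lambda$, each shortest outside the $k$-span of its predecessors. By Minkowski's theorem they generate an $O$-submodule of bounded index, and $H(Z)\asymp\prod|z_i|^e$. A dyadic box $|z_i|\asymp Y_i$ contains $\ll T^N$ tuples, where $T=\prod Y_i^e$. Adding multiples of $z_1$ to $z_j$ produces $\gg Y_j/Y_1$ tuples spanning $Z$ in a slightly larger box. So the box accounts for $\ll T^NY_1/Y_j$ subspaces. Summing over boxes gives (1) and the ``if'' part of (2).

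Conversely, $Z$ is spanned by $\ll(Y^{je}/H(Z))^j$ tuples in the ball of radius $Y$. The $Z$ with $H(Z)\leq\epsilon Y^{je}$ therefore account for a proportion $O(\epsilon^{N-j})$ of the tuples, and each other $Z$ for $O_\epsilon(1)$ tuples. This proves (2).

For (3), read $\gamma$ off the Gram matrix of the tuple. Its primes divide a nonzero determinant of size $T^{O(1)}$, so $\gamma\ll T^\epsilon$. Hence for a small $\eta>0$ we may ignore the boxes with $Y_1<T^{\eta}$. In the other boxes, tuples are equidistributed modulo ideals of norm at most $T^{\eta/2}$.

As in \cite{Lan}, split the primes dividing the determinant into $O(1)$ groups, each with product of norm at most $T^{\eta/2}$, and $O(1)$ leftover primes. This gives
\[
\gamma^b\ll\sum_{\Nm\mathfrak a\leq T^{\eta/2}}\mu^2(\mathfrak a)\prod_{\p\mid\mathfrak a}(\gamma_\p^{b'}-1),\qquad b'=O(b),
\]
where $\gamma_\p$ is the local factor. The conditions $\kappa_\p\geq1$ and $\kappa_\p\geq2$ have codimension $1$ and at least $2$. So each $\gamma_\p^{b'}-1$ has mean $O(q^{-2})$, and the mean of $\gamma^b$ is bounded.

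The same equidistribution shows that $\sum_{q>Q,\,\kappa_\p=1}q^{-1}$ has mean $O(1/Q)+o(1)$. Ekedahl's geometric sieve \cite[Theorem 3.3]{Bh}, applied after restriction of scalars, disposes of the tuples with $\kappa_\p\geq2$ for some $q>Q$.
\end{proof}

\section{For congruence lattices}
In this section $n\geq3$, and $\Gamma$ contains $\Gamma_0$ and normalizes $K$. Let $\mathcal X$ be the Grassmannian of $r$-dimensional subspaces of $V$. Let $\mathcal X^+\subset\mathcal X(k_{\nu_0})$ be the open set of those of signature $(m,1)$, that is, the space of $m$-planes of $\mathbb H^n$. For rational $W\in\mathcal X^+$ put
\[
U=W^\perp,\qquad G_W=\Spin(W),\qquad\Gamma_W=G_W(k)\cap K,\qquad h(W)=h(G_W),
\]
and let $S_W\subset M$ be the corresponding submanifold. A set of such $W$ is \emph{negligible} if it has density zero inside every compact $\Omega\subset\mathcal X^+$.

\subsection{Volume computation through spin groups}
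An element of $\Gamma_0$ preserving $W$ acts with finite order on the totally definite space $U$, and hence trivially. So $\Gamma_W$ is the stabilizer of $W$ in $\Gamma_0$. Put $\beta_\p(W)=h_\p(G_W)\vol(G_W(k_\p)\cap K_\p)$. By strong approximation and the Tamagawa number of $G_W$,
\begin{equation}\label{vol}
\vol(S_W)=\frac{c_0\,h(W)}{i(W)\prod_\p\beta_\p(W)}.
\end{equation}
Here $c_0$ depends only on $k$ and $m$, and $i(W)\leq[\Gamma:\Gamma_0]$ is the index of $\Gamma_W$ in the group that the stabilizer in $\Gamma$ induces on the plane.

Each $\beta_\p$ is locally constant on nondegenerate subspaces. It is bounded above and below, because $K_\p$ contains $\exp(\p^s\mathfrak g_\p)$ for some $s$.

For good $\p$, the group $G_W(k_\p)\cap K_\p$ is the stabilizer of a basis of $U\cap\Lambda_\p$. This stabilizer is smooth, since $\Spin(\Lambda_\p)$ acts with surjective differential on the smooth scheme of primitive frames with a given Gram matrix. Its special fibre is an extension of $\Spin_j$ by a connected unipotent group, where $j=r-\kappa_\p(W)$ and $\Spin_j=\mu_2$ for $j\leq1$. Hence
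\begin{equation}\label{beta}
\beta_\p(W)=|\Spin_j(\mathbb F_q)|\,q^{-j(j-1)/2},\qquad\gamma(W)^{-1}\ll\prod_\p\beta_\p(W)\ll\gamma(W).
\end{equation}
When $j\geq2$, the theorems of Witt and Hensel show that $K_\p$ is transitive on these frames.

Let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\mathrm O(V)(k)$. For $x\in\mathcal X(\A_f)$, let $i^*(x)$ be the number of cosets $g\in\tilde\Gamma/\Gamma_0$ such that, for every $\p$, $g$ agrees on $x_\p^\perp$ with an element of $K_\p$. Each of these conditions is $K_\p$-invariant, and it holds automatically if $\p$ is good and $\kappa_\p\leq1$.

\begin{lemma}\label{special}
Outside a negligible set, $i(W)=i^*(W)$ and no nontrivial element of $\Gamma$ fixes the plane of $W$ pointwise.
\end{lemma}
\begin{proof}
Elements of $\Gamma$ are represented by similitudes of $V$ with bounded denominators and finitely many multipliers. Suppose that $W\in\Omega$, that $U$ is $B$-round, and that one of these similitudes preserves $U$. Its matrix in a short basis of $U$ lies in a finite set depending only on $B$ and $\Omega$. A non-scalar matrix is a similitude only for a proper subvariety of Gram matrices. So by Lemma \ref{sieve}, outside a negligible set the stabilizer of $W$ acts on $U$ by scalars. A nontrivial element fixing the plane pointwise is then the involution in that plane, and finitely many planes in $\Omega$ have this property.

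For the remaining $W$, the stabilizer is identified with $\{g\in\tilde\Gamma:g|_U=1\}$. So $i(W)$ counts the cosets $g\Gamma_0$ for which $g$ agrees on $U$ with an element of $\Gamma_0$. The elements of $G$ agreeing with $g$ on $U$ form a $G_W$-torsor, which has points at every real place. By the Hasse principle and strong approximation, it meets $\Gamma_0$ if and only if it meets every $K_\p$.
\end{proof}
We put $\rho(x)=c_0\big/\big(i^*(x)\prod_\p\beta_\p(x_\p)\big)$.

\subsection{Counting the subform submanifolds}
We have $\mathrm{Lie}\,G_W=\bigwedge^2W$. By the product formula, $h$ is the height for an adelic metric on $\mathcal O(m)$, given at the real places by the trace form. At $\nu_0$ we use this metric only over $\mathcal X^+$. In particular $h\asymp H^m$ on $\Omega$.

The anticanonical bundle of $\mathcal X$ is $\mathcal O(N)$. By \cite{FMT} and \cite[\S\S5--6]{Pey}, the measures $X^{-\alpha}\sum_{h(W)<X}\delta_W$ converge vaguely to a Tamagawa measure $\mu_0\times\mu'$. Here $\mu_0$ is an invariant measure on $\mathcal X^+$, and $\mu'$ is a finite product measure over the other places. For $\psi\in C_c(\mathbb H^n)$, let $\Psi(W)$ be the integral of $\psi$ over the plane of $W$. We normalize $\mu_0$ by Crofton's formula $\int\Psi\,d\mu_0=\int\psi$.

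\begin{proposition}\label{cong}
The number of subform submanifolds of volume less than $X$ is asymptotic to
\[
\frac{n+1}{n-m+1}\,\vol(M)\Big(\int\rho^{-\alpha}d\mu'\Big)X^{(n-m+1)/m}.
\]
Those coming from a $\Gamma$-invariant negligible set number $o(X^{(n-m+1)/m})$.
\end{proposition}
\begin{proof}
Take $\psi\geq0$ such that $\psi^\Gamma=\sum_{g\in\Gamma}\psi\circ g$ is at most $1$, and equals $1$ except at depth more than $s$ in a fixed system of cusp neighbourhoods. If $w$ is the order of the pointwise stabilizer of the plane of $W_0$, then
\begin{equation}\label{unfold}
\sum_{W\in\Gamma W_0}\Psi(W)=\frac1w\int_{S_{W_0}}\psi^\Gamma .
\end{equation}
A plane meets a horoball in a ball or a horoball, and the points of depth more than $s$ are at distance at least $s$ from its boundary. So the last integral lies between $(1-e^{-s})\vol(S_{W_0})$ and $\vol(S_{W_0})$.

Let $\mathcal E\subset\operatorname{supp}\Psi$ have upper density $\eta$. A subspace with $h(W)\asymp T>BX$ and $\vol(S_W)<X$ has $\gamma(W)\gg T/X$, by \eqref{vol} and \eqref{beta}. Applying Lemma \ref{sieve}(3) to $\gamma^{\alpha+1}$ gives, for large $X$,
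\begin{equation}\label{tail}
\#\{W\in\mathcal E:\vol(S_W)<X\}\ll(\eta B^\alpha+B^{-1})X^\alpha .
\end{equation}

Define $\rho_Q$ like $\rho$, using only the primes with $q\leq Q$. It is bounded above and below, and is continuous almost everywhere. Therefore
\[
\sum_{\rho_Q(W)h(W)<X}\Psi(W)\sim X^\alpha\int\psi\int\rho_Q^{-\alpha}d\mu'.
\]
By Lemmas \ref{sieve}(3) and \ref{special}, $\vol(S_W)/(\rho_Q(W)h(W))$ is arbitrarily close to $1$ outside a set of small upper density, once $Q$ is large. By \eqref{beta} and dominated convergence, $\int\rho_Q^{-\alpha}d\mu'$ tends to $\int\rho^{-\alpha}d\mu'\in(0,\infty)$.

Now use \eqref{tail}, and let $Q$ and then $s$ tend to infinity. The total volume of the subform submanifolds of volume less than $X$ is asymptotic to $\vol(M)X^\alpha\int\rho^{-\alpha}d\mu'$, and a negligible set contributes $o(X^\alpha)$. Partial summation finishes the proof.
\end{proof}

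\section{For non-congruence lattices}
Now let $n\geq4$. Let $\Gamma'$ be a normal subgroup of finite index in $\Gamma_0$ that is dense in $K$. Let $\varphi:\Gamma_0\to F=\Gamma_0/\Gamma'$ be the quotient map, and put $F_W=\varphi(\Gamma_W)$. The aim of this section is the following.
\begin{theorem}\label{onto}
We have $F_W=F$ for all $W$ outside a negligible set.
\end{theorem}
It suffices to treat $m=2$. Indeed, a round $W\in\Omega$ is spanned by a tuple of comparably short lattice vectors, the first of which is timelike. If $F_W\neq F$, then the span $W'$ of the first three vectors has $F_{W'}\subset F_W\neq F$. Two applications of Lemma \ref{sieve}(2) reduce the theorem to the case of $W'$. So in this section $\dim W=3$.

\subsection{The congruence kernel}
Let $\hat G$ be the completion of $G(k)$ with respect to all arithmetic subgroups. There is an exact sequence
\[
1\to C\to\hat G\to G(\A_f)\to1
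\]
with $C$ profinite. The preimage $\hat K$ of $K$ is the profinite completion of $\Gamma_0$. So $\varphi$ extends to $\hat K$, and $F=C/C_1$ for an open normal subgroup $C_1\subset C$. The closure $\hat G_W$ of $G_W(k)$ maps onto $G_W(\A_f)$, and $F_W=\varphi(\hat G_W\cap\hat K)$. Let $C_0$ be the closure of $[C,\hat G]$, and put $F_0=\varphi(C_0)$.

We use the following known facts, in which $\p$ is good.
\begin{enumerate}
\item[(a)] The $\{\infty,\p\}$-arithmetic subgroups of $G(k)$ are congruence subgroups. The congruence kernel is central by theorems of Kneser, Rapinchuk and Tomanov for $N\geq5$ \cite{Kn,PR2}, and the metaplectic kernel is trivial \cite{PR1}. Also $G(k)$ has no nontrivial finite quotient \cite[Chapter 9]{PlR}.
\item[(b)] $|C/C_0|\leq2$, since the only roots of unity in $k$ are $\pm1$ \cite{PR1}.
\item[(c)] An unbounded open subgroup of $G(k_\p)$ is the whole group \cite{Pra}.
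\item[(d)] The kernel of a topologically perfect central extension of $G(k_\p)$ is a quotient of the group of roots of unity of $k_\p$. It is generated by the Steinberg symbols $\{\cdot,\cdot\}$ of a long root $\mathrm{SL}_2$, which factor through the norm residue symbol \cite{Deo}.
\end{enumerate}
The group $G(\A_f)$ acts on the set of open normal subgroups of $C$, with open stabilizers.

\begin{lemma}\label{csp}
Let $\p$ be good. An open normal subgroup $C'\subset C$ with unbounded stabilizer in $G(k_\p)$ contains $C_0$. Moreover $C/C_0$ is generated by $\{t,\pi\}$, for any non-square unit $t$ and uniformizer $\pi$ of $k_\p$.
\end{lemma}
\begin{proof}
By (c), $G(k_\p)$ stabilizes $C'$, and hence all its $\hat G$-conjugates. Let $C''$ be the intersection of these conjugates. The group $G(k_\p)$ has no nontrivial finite quotient. So if $C^*$ is a finite intersection of conjugates, the outer action of $G(k_\p)$ on $C/C^*$ is trivial. By compactness, every element of $G(k_\p)$ has a lift to $\hat G/C''$ that centralizes $C/C''$.

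These lifts form a central extension of $G(k_\p)$. Its closed commutator subgroup $E$ is normal in $\hat G/C''$. The quotient by $E$ is an extension of $G(\A_f^\p)$ by a profinite group, and $G(k)$ is dense in it. Its compact open subgroups pull back to $\{\infty,\p\}$-arithmetic groups. By (a), the profinite kernel is trivial.

Thus $C/C''\subset E$. By (d) it is finite and generated by symbols, and by (a) it is centralized by $G(k)$. So $C''\supset C_0$. For the last claim take $C'=C_0$ and use (b).
\end{proof}

For good $\p$ with $\kappa_\p(W)=1$, the lattice $W\cap\Lambda_\p$ is the orthogonal sum of a unimodular binary lattice and a line. Put $\varepsilon_\p=1$ if the binary lattice is split, and $\varepsilon_\p=-1$ otherwise.

\begin{lemma}\label{central}
Outside a negligible set, $F_WF_0=F$.
\end{lemma}
\begin{proof}
The condition that $\p$ exactly divides the discriminant of $W\cap\Lambda$, with $\varepsilon_\p=1$, has density $\gg1/q$. These conditions are independent by equidistribution, so almost every $W$ has such a good prime $\p$.

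Then $W\cap\Lambda_\p$ lies in a sum of two unimodular hyperbolic planes in $\Lambda_\p$. Identify that sum with $(M_2(O_\p),\det)$ in such a way that $W$ is orthogonal to $\varpi=\mathrm{diag}(\pi,1)$. Its spin group is a product of two long root subgroups $\mathrm{SL}_2$, in which $G_W(k_\p)=\{(\varpi g\varpi^{-1},g)\}$.

Work in the central extension $\hat G/C_0$, where the lifts of the two factors commute. The canonical lifts of the root elements of $G_W(k_\p)$ are commutators, so they lie in the image of $\hat G_W$. Form Steinberg's element $h(t)=w(t)w(1)^{-1}$ from them. Conjugation by $\varpi$ takes $w(t)$ to $w(\pi t)$. In terms of the two factors, the element is therefore
\[
h_1(\pi t)h_1(\pi)^{-1}h_2(t)=\{t,\pi\}^{-1}h_1(t)h_2(t).
\]
For a unit $t$, each $h_i(t)$ is a product of commutators of elements of $\hat K/C_0$, so it dies in the abelian group $F/F_0$. Thus the image of $F_W$ in $F/F_0$ contains $\{t,\pi\}$, and Lemma \ref{csp} applies.
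\end{proof}

\subsection{Pairs of points}
Let $\Sigma$ be a finite set of primes containing the bad ones and a good prime $\p_0$. Let $b$ be a $\Sigma$-unit that is negative at $\nu_0$ and positive at the other real places. For $\p\in\Sigma$, fix $v_\p\in V_\p$ of norm $b$ and a small open normal subgroup $K'_\p\subset K_\p$.

Choose a compact open set $\mathcal N_\p\subset K'_\p v_\p$ whose elements span nondegenerate planes with $v_\p$. For $\p=\p_0$, require these planes to be hyperbolic. A pair $(v,v')$ of vectors of norm $b$ in $V$ is \emph{admissible} if:
\begin{itemize}
\item it lies in $K_\p(\{v_\p\}\times\mathcal N_\p)$ for $\p\in\Sigma$;
\item it spans a primitive sublattice of $\Lambda_\p$ for $\p\notin\Sigma$;
\item $z=(v,v')/b$ exceeds $1$ at $\nu_0$.
\end{itemize}
We call the pair \emph{good} if, for every $W$ containing it, $F_W$ contains an $F$-conjugate of each element of $F_0$.

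\begin{proposition}\label{good}
If the $K'_\p$ are small enough, then only $o(R^{n-1})$ of the $\Gamma_0$-orbits of admissible pairs with $z\leq R$ at $\nu_0$ fail to be good.
\end{proposition}
\begin{proof}
The vectors $v$ and $v'$ lie in finitely many $\Gamma_0$-orbits, independently of the $K'_\p$. So we may fix $v$. Conjugation by $v$ in the Clifford algebra extends to an involution $\tau$ of $\hat G$. Put $x=vv'/b$, the composite of the reflections in the two points. If the $K'_\p$ are small, then $x\in\Gamma_0$, and $x\in\Gamma_W$ for every $W$ containing the pair.

\emph{Step 1: $\varphi(x)\in F_0$.} Choose $g\in G(k)$ with $gv=v'$, so that $x=g^\tau g^{-1}$. By weak approximation in $G_v=\Spin(v^\perp)$, we may assume that $g=\kappa s$ in $G(\A_f)$, where $\kappa\in\prod_\Sigma K'_\p\prod_{\p\notin\Sigma}K_\p$ and $s\in G_v(\A_f^\Sigma)$.

By (b), the map $g\mapsto g^\tau g^{-1}$ descends to a continuous map $G(\A_f)\to\hat G/C_0$. On $G_v(\A_f^\Sigma)$ it is a homomorphism to $C/C_0$, and it is trivial because the local factors are perfect. On $K\cap K^\tau$, composing it with $\varphi$ gives a character with values in $F/F_0$. This character is trivial on $K_\p$ for $\p\notin\Sigma$, and on small $K'_\p$. The claim follows.

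\emph{Step 2: a condition on the profinite group.} Write $v'=gv_1$, with $v_1$ fixed and $g\in\Gamma_0$. Then $x=x(g)=g^\tau(vv_1/b)g^{-1}$. This formula extends continuously to the compact open set $\mathcal V$ of $g\in\hat K$ for which $(v,gv_1)$ satisfies the conditions at $\Sigma$.

For $g\in\mathcal V$, let $P$ be the hyperbolic plane spanned by $v$ and $gv_1$ at $\p_0$. Let $t\in\Spin(P)(k_{\p_0})$ be a square generating an unbounded subgroup; locally it can be chosen continuously in $g$. Then $t^\tau=t^{-1}$, and $t$ commutes with the image of $x(g)$ in $G(\A_f)$. For a lift $\hat t\in\hat G$ put
\[
y_i(g)=\varphi(\hat t^{\,i}x(g)\hat t^{-i}),\qquad i\geq0.
\]
The $F$-conjugacy class of $y_i(g)$ does not depend on the lift. By Step 1, (b), and the fact that $t$ is a square, $y_i(g)\in F_0$.

If $g\in\Gamma_0$ and $W$ contains the pair, we can choose $\hat t\in\hat G_W$, and then all the $y_i(g)$ lie in $F_W$. So the pair is good whenever the $y_i(g)$ meet every $F$-conjugacy class in $F_0$. This is an open condition on $g$.

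We claim that it holds for almost every $g\in\mathcal V$. Granting this, the set where it fails lies in finitely many cosets of an open subgroup, of arbitrarily small total measure. The lattice point theorem \cite{LP}, applied to the corresponding subgroup of finite index in $\Gamma_0$, then proves the proposition.

\emph{Step 3: independence.} Fix $g$ and $\hat t$, and let $c\in C$ be Haar distributed. Since $x(cg)=c^\tau x(g)c^{-1}$, we have
\[
y_i(cg)=a_i'(c)\,y_i(g)\,a_i(c)^{-1},\qquad a_i(c)=\varphi(\hat t^{\,i}c\,\hat t^{-i}),\quad a'_i(c)=a_i(c^\tau).
\]
The kernels of $a_i$ and $a_i'$ are $t^{-i}C_1t^i$ and $t^iC_1^\tau t^{-i}$. We show that for every open normal subgroup $C_2\subset C$,
\begin{equation}\label{indep}
a_i(C_2\cap\ker a_i')\supset F_0\quad\text{for all large }i.
\end{equation}

Take $1\neq u\in G(k_{\p_0})$ with $t^{-i}ut^i\to1$. Contraction groups lift modulo closed invariant subgroups \cite[Theorem 3.8]{BW}. So $u$ has a lift $\hat u$ with $\hat t^{-i}\hat u\hat t^{\,i}\to1$. After replacing $\hat u$ by a late term of this sequence, it acts trivially on $C/C_2$ and on $C/\ker a'_i$ for every $i\geq0$. It therefore normalizes every normal subgroup of $C$ containing $C_2\cap\ker a_i'$. Hence
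\[
B_i=t^i\big(\ker a_i\cdot(C_2\cap\ker a'_i)\big)t^{-i}\supset C_1
\]
is stabilized by $t^iut^{-i}$, which tends to infinity. There are finitely many possibilities for $B_i$. By Lemma \ref{csp}, any that occurs infinitely often contains $C_0$. This is \eqref{indep}.

Now choose $i_1<i_2<\cdots$ by \eqref{indep}, taking for $C_2$ the intersection of the kernels of all the earlier $a_{i_s}$ and $a'_{i_s}$. Conditionally on its predecessors, $y_{i_s}(cg)$ is uniform on $F_0$. So almost surely every element of $F_0$ occurs, and the claim follows from Fubini's theorem.
\end{proof}

\subsection{Counting the pairs on a surface}
We next show that a typical surface carries the expected number of admissible pairs. Assume that $\Sigma$ contains the primes of norm less than $7$, and that the ring of $\Sigma$-integers is principal. For each $\p\in\Sigma$, fix a nondegenerate ternary space $W_\p^0\subset V_\p$ containing $v_\p$ and meeting $\mathcal N_\p$.

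Let $\mathcal W$ be the set of rational $W\in\mathcal X^+$ that are $K_\p$-conjugate to $W_\p^0$ for $\p\in\Sigma$, and have $\kappa_\p(W)\leq1$ for $\p\notin\Sigma$. To $W\in\mathcal W$ we attach:
\begin{itemize}
\item the prime-to-$\Sigma$ discriminant ideal $\D$ of $W\cap\Lambda$;
\item the square class $D=-b\det W$, which is determined by $\D$ up to $O(1)$ choices;
\item the signs $\varepsilon=(\varepsilon_\p)_{\p\mid\D}$.
\end{itemize}
Let $\omega$ count the prime factors outside $\Sigma$.

\begin{proposition}\label{edges}
There are arbitrarily small $\eta_0>0$ with the following property. For every $\eta>0$ there is $\epsilon>0$ such that, for large $Y$ and $R=Y^{\eta_0}$, all but $\eta Y^{(n-1)/2}$ of the $\Gamma_0$-orbits of $W\in\mathcal W$ with $\Nm\D\leq Y$ contain at least $\epsilon R$ $\Gamma_W$-inequivalent admissible pairs with
\begin{equation}\label{range}
R\leq z\leq2R\ \text{ at }\nu_0,\qquad|z|<\tfrac12\ \text{ at the other real places}.
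\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the number of pairs with a given $z$.} Put $\delta=\delta_z=z^2-1$. Take $z$ integral outside $\Sigma$, satisfying \eqref{range}, with $\delta$ prime to $\D$. Take it also in a small congruence class at $\Sigma$, realized by pairs in $\{v_\p\}\times(\mathcal N_\p\cap W_\p^0)$.

The pairs in $W$ with this Gram matrix form an $\SO(W)$-torsor. Let $\mathcal K_\p$ be $\SO(W_\p)\cap\SO(\Lambda_\p)$ for $\p\notin\Sigma$, and the image of $G_W(k_\p)\cap K_\p$ for $\p\in\Sigma$. We bound from below the number of $\mathcal K_\p$-orbits of locally admissible pairs.
\begin{itemize}
\item If $\p\nmid\D\delta$ or $\p\in\Sigma$, there is at least one.
\item If $\p\mid\delta$ and $\p\notin\Sigma$, there are at least $1+(D/\p)$. The vector $v'-zv$ must reduce to an isotropic line of the binary lattice $v^\perp\cap W\cap\Lambda_\p$, which has that many isotropic lines.
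\item If $\p\mid\D$, there are at least $1+\varepsilon_\p(\delta/\p)$. The pair must span a unimodular binary summand $P$. The rotation that is a reflection on $P$ and $-1$ on $P^\perp\cap W$ acts by $-1$ on the discriminant group, so it gives a second orbit. If $\p\,\|\,\D$, its spinor norm has odd valuation.
\end{itemize}

If all these numbers are positive, the torsor has a rational point by the Hasse--Minkowski theorem. By strong approximation, an adelic orbit then contains a rational pair whenever its spinor norm is trivial in the fixed finite group
\[
\mathcal G=\A_f^\times\big/\,k_+^\times\,\A_f^{\times2}\prod_{\p\notin\Sigma}O_\p^\times,
\]
where $k_+^\times$ consists of the totally positive elements. Suppose that the primes $\p\,\|\,\D$ generate $\mathcal G$, as they do outside a set of ideals of density zero. Then the spinor norms are equidistributed in $\mathcal G$. So the number of inequivalent admissible pairs with this $z$ is at least
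\begin{equation}\label{local}
\frac1{|\mathcal G|}\prod_{\p\mid\D}\big(1+\varepsilon_\p(\delta/\p)\big)\prod_{\p\mid\delta,\ \p\notin\Sigma}\big(1+(D/\p)\big).
\end{equation}

\emph{Step 2: the number of $W$ with given invariants.} The triple $(\D,D,\varepsilon)$ determines the genera of $W\cap\Lambda$ and $U\cap\Lambda$. The first genus has $O(1)$ classes. The lattice $\Lambda$ is recovered from the two lattices by a gluing map, which consists of a sign at each $\p\mid\D$ and bounded data at $\Sigma$. The automorphisms of $W\cap\Lambda$ realize every sign change with trivial spinor norm in $\mathcal G$. So the number of $\Gamma_0$-orbits with these invariants is $\ll$ the class number of $U\cap\Lambda$.

That lattice has rank $n-2\geq2$ and cyclic discriminant group outside $\Sigma$. By Siegel's mass formula its class number is
\[
\ll(\Nm\D)^{(n-3)/2}\,2^{-\omega(\D)}w,\qquad w=\prod_{\p\mid\D}(1+O(1/q)).
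\]
For $n=4$, $w$ has the extra factor $L(1,\chi)$, where $\chi$ is the quadratic character of $U$. The mean square of $w$ over $\Nm\D\leq Y$ is bounded. For the $L$-values this is the usual consequence of the smoothed P\'olya--Vinogradov inequality, applied first to truncate the series at $Y^{1/2+\epsilon}$ and then to the sum over $\D$.

Give each triple the weight $2^{-\omega(\D)}$. By Cauchy--Schwarz, it suffices to show that the sum of \eqref{local} over $z$ is at least $\epsilon R$ outside a set of triples of weight at most $\eta Y$.

\emph{Step 3: conditioning.} Let $\Sigma_1$ consist of $\Sigma$ and the primes with $q\leq Q$. At each prime of $\Sigma_1\setminus\Sigma$, fix the valuation of $\D$, the square class of $D$, and the sign $\varepsilon_\p$ if it is defined. Finitely many such choices cover all but a small weight. At a cost of $O(Y/Q)$, we may assume that the prime-to-$\Sigma_1$ part $\D_1$ of $\D$ is squarefree. It ranges over one coset in the class group dual to the quadratic characters unramified outside $\Sigma_1$, and it determines $D$.

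Restrict $z$ to a congruence class at $\Sigma_1$ on which $\delta_z$ has fixed local square classes. At the primes of $\Sigma_1\setminus\Sigma$, require $\delta_z$ to be a unit, with $(\delta_z/\p)=\varepsilon_\p$ when $\p\mid\D$. Let $\mathcal Z$ be the resulting set of $z$ satisfying \eqref{range}. After rescaling by a unit, $\mathcal Z$ is a lattice coset in a cube. So $|\mathcal Z|\asymp R$, and $\mathcal Z$ is equidistributed with a power saving modulo ideals prime to $\Sigma_1$ of norm at most $R^{\eta_1}$, for some $\eta_1>0$.

In the rest of the proof all primes and ideals are prime to $\Sigma_1$. Put
\[
\Xi=\sum_{\substack{z\in\mathcal Z\\(\delta_z,\D_1)=1}}\ \prod_{\p\mid\D_1}\big(1+\varepsilon_\p(\delta_z/\p)\big)\prod_{\p\mid\delta_z}\big(1+(D/\p)\big).
\]
By Hilbert reciprocity, $\Xi=0$ unless
\begin{equation}\label{sign}
\prod_{\p\mid\D_1}\varepsilon_\p=\prod_{\nu\in\Sigma_1\cup\infty}(\delta_z,D)_\nu .
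\end{equation}
The invariants of every $W$ satisfy \eqref{sign}. Indeed, its even Clifford algebra has invariant $(\delta_z,D)_\nu$ at the places on the right, $\varepsilon_\p$ at $\p\mid\D_1$, and $1$ elsewhere.

Let $\mathbb E$ denote the mean over $\D_1$ and over all signs. Write $o_Q(1)$ for a quantity that tends to $0$, uniformly in our choices, when $Y\to\infty$ and then $Q\to\infty$. We will prove
\begin{equation}\label{mom}
\mathbb E\,\Xi\geq(1-o_Q(1))|\mathcal Z|,\qquad\mathbb E\,\Xi^2\leq(2+o_Q(1))|\mathcal Z|^2 .
\end{equation}
Exactly half of the signs satisfy \eqref{sign}, so both moments double on that half. Chebyshev's inequality then gives $\Xi\geq|\mathcal Z|$ outside a proportion $o_Q(1)$ of it, which proves the proposition.

\emph{Step 4: the moments.} For a squarefree ideal $\mathfrak d$ with generator $d$, reciprocity gives $(D/\mathfrak d)=\pm(d/\D_1)$, with a sign independent of $\D_1$. We detect the coset of $\D_1$ by characters $\theta$. Sums over $\D_1$ are evaluated by Perron's formula and the convexity bound, with relative error $R^{O(1)}Y^{-\eta_2}$ for some $\eta_2>0$. This is negligible for small $\eta_0$.

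In the first moment, the first product has mean $1$ over the signs. Expand the second as $\sum_{\mathfrak d\mid\delta_z}(D/\mathfrak d)$. Only $\mathfrak d=1$ gives a main term, and it is at least $1-\sum_{\p\mid\delta_z}q^{-1}$. The mean of the last sum over $\mathcal Z$ is $o_Q(1)$.

For the second moment, fix $z,z'$ and put $\chi=(\delta_z\delta_{z'}/\cdot)$. Let $j$ be the number of common prime factors of $\delta_z$ and $\delta_{z'}$. After averaging over the signs, the summand is
\[
2^j\prod_{\p\mid\D_1}(1+\chi(\p))\sum_{\mathfrak d\mid\delta_z\delta_{z'}}\mu^2(\mathfrak d)(D/\mathfrak d),\qquad(\D_1,\delta_z\delta_{z'})=1.
\]
For each $(\mathfrak d,\theta)$, the Dirichlet series over $\D_1$ is $L(s,\theta(d/\cdot))\,L(s,\theta(d/\cdot)\chi)$ times an Euler product that converges absolutely for $\mathrm{Re}\,s>\frac12$. If $\chi$ is ramified outside $\Sigma_1$, at most two pairs $(\mathfrak d,\theta)$ give a pole, and the poles are simple. Comparing the residues with the count of all $\D_1$ bounds the mean of the summand by
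\[
2\,(1+O(1/Q))\,2^jL_\chi+o(1),\qquad L_\chi=\sum_{\mathfrak n}\frac{\chi(\mathfrak n)}{\Nm\mathfrak n}.
\]

The conductor of $\chi$ has norm $\ll R^4$. The number of primitive characters of such conductor with a zero in $\mathrm{Re}\,s\geq1-\eta_3$, $|\mathrm{Im}\,s|\leq R$, is $\ll R^{O(\eta_3)}$ \cite{TZ}. Choose $\eta_3$ so that this is $\ll R^{1/2}$. Call these characters, and those unramified outside $\Sigma_1$, exceptional.

A given character arises from $\ll R^{1+\epsilon}$ pairs $(z,z')$. Indeed, once $z$ is fixed, $z'+\sqrt{\delta_{z'}}$ is a $\Sigma_1$-unit of height $R^{O(1)}$ in a fixed quadratic extension. The mean of any summand is $\ll R^\epsilon\log Y$. So the exceptional pairs contribute $o(R^2)$.

For the other pairs, the zero-free region allows us to truncate $L_\chi$ at $\Nm\mathfrak n\leq R^{\eta_1/2}$ with error $o(1)$. We have $\sum_{z\bmod\p}((z^2-1)/\p)=-1$. So the mean of $\chi(\mathfrak n\mathfrak n')$ over $\mathcal Z^2$ is at most $(\Nm\mathfrak s)^{-2}$ plus a power-saving error, where $\mathfrak s$ is the squarefree part of $\mathfrak n\mathfrak n'$. Hence the truncated sum has mean square $1+o_Q(1)$.

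Finally, let $p(\mathfrak d)$ be the proportion of $z\in\mathcal Z$ with $\mathfrak d\mid\delta_z$. The mean of $4^j$ is $\sum\mu^2(\mathfrak d)3^{\omega(\mathfrak d)}p(\mathfrak d)^2$. For $\Nm\mathfrak d\leq R^{\eta_1}$ we have $p(\mathfrak d)\sim2^{\omega(\mathfrak d)}/\Nm\mathfrak d$. For larger $\mathfrak d$ we have $p(\mathfrak d)\ll R^{\epsilon-\eta_1}$, while $\sum p(\mathfrak d)\ll R^\epsilon$. So this mean is $1+o_Q(1)$ as well, and Cauchy--Schwarz gives \eqref{mom}.
\end{proof}

\subsection{Proof of Theorem \ref{onto}}
Suppose that the ternary $W\in\Omega$ with $F_W\neq F$ have positive upper density. We pass to subsets that still have positive upper density.

By Lemmas \ref{sieve} and \ref{central}, we may assume that $U$ is $B$-round, that $\gamma(W)\leq B$, and that $F_WF_0=F$. We may also assume that $\kappa_\p(W)\leq1$ outside a large finite set $\Sigma_0$, and fix the isometry classes of the $W_\p$ for $\p\in\Sigma_0$.

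By Dirichlet's theorem there is a $b$ with the required signs, represented by these $W_\p$, which is a unit outside $\Sigma_0$ and one arbitrarily large prime $\p_0$. Discard the $W$ that degenerate modulo $\p_0$. The others contain a hyperbolic plane at $\p_0$, and this plane represents $b$. Put $\Sigma=\Sigma_0\cup\{\p_0\}$. By equidistribution, finitely many $\prod_\Sigma K_\p$-orbits contain all but a small density of the $W$, so we may fix one of them. We can now choose $v_\p$, $K'_\p$ and $\mathcal N_\p$ so that Propositions \ref{good} and \ref{edges} apply.

For arbitrarily large $T$, there remain $\gg T^{n+1}$ subspaces with $H(W)\asymp T$, and so with $\Nm\D\asymp T^2$. By \eqref{vol} and \eqref{unfold}, each $\Gamma_0$-orbit contains $\ll T^2$ of them. So they lie in $\gg T^{n-1}$ orbits. By Proposition \ref{edges}, with $R$ a small power of $T$, these give $\gg RT^{n-1}$ orbits of triples $(W,v,v')$ satisfying \eqref{range}.

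None of these pairs is good. If one were, the $F$-conjugates of $F_W\cap F_0$ would cover $F_0$. Since $F=F_0F_W$, so would its $F_0$-conjugates. A finite group is not the union of the conjugates of a proper subgroup, so we would get $F_0\subset F_W$ and $F_W=F$.

On the other hand, fix an admissible pair satisfying \eqref{range}, with span $P$. The lattice $P^\perp\cap\Lambda$ is totally definite of rank $n-1$. With respect to $f$, it has covolume $\asymp R$ and successive minima $\ll R$. If one of our $W$ contains $P$, then $U$ is spanned by $n-2$ vectors of this lattice of $f$-length $\ll T^{1/(e(n-2))}$. So there are $\ll T^{n-1}R^{-(n-2)}$ such $W$. By Proposition \ref{good}, the number of orbits of triples is
\[
o(R^{n-1})\,T^{n-1}R^{-(n-2)}=o(RT^{n-1}),
\]
a contradiction.\qed

\section{For submanifolds over larger fields}
\begin{theorem}\label{weil}
Let $\Gamma$ be of simplest type or quaternionic. The number of $m$-dimensional totally geodesic submanifolds of volume less than $X$ with $k'\neq k$ is $O(X^{(n-m+3/4)/m})$.
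\end{theorem}
Fix $d=[k':k]\geq2$, and put $u=N-dr\geq0$, $\ell=r(r-1)/2$ and $t=(N-\frac14)/m$. We will show that $\sum\vol(S)^{1-t}$ converges, which implies the theorem.

Let $\mathcal Y$ be the variety of self-adjoint, possibly non-unital, embeddings $y:k'\to\mathcal A$ whose primitive idempotents have rank $r$. Put $W=y(1)V$ and $U=W^\perp$. The group $G'=\SO(\mathcal A,*)$ is transitive on $\mathcal Y$. The connected stabilizer of $y$ is $J\times\SO(U)$, where $J=\mathrm{Res}_{k'/k}\SO(W)$. Write $h_\p(y)=h_\p(J)$. Let $Z_\p$ be the integral of $h_\p^{-t}$ for the quotient measure, taken over $\{h_\p>1\}\subset\mathcal Y(k_\p)$ if $\p$ is good and over all of $\mathcal Y(k_\p)$ if $\p$ is bad.

\subsection{Local computation through lattices}
Let $\p$ be good. Put $E=k'\otimes k_\p$, and let $\Delta_\p$ be the norm of its discriminant. Give $E$ the measure that is self-dual for the trace, so that $\vol(O_E)=\Delta_\p^{-1/2}$.

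For an $O_\p$-lattice $L\subset E^r$, let $L^\vee$ be its trace dual, $L_-$ its largest $O_E$-submodule, and $L_+=O_EL$. Put $I_-=[L:L_-]$, $I_+=[L_+:L]$, $\Theta=L_+/L_-$, and
\[
\sigma^\pm(L)=\vol\{T\in M_r(E):{}^tT=\pm T,\ TL^\vee\subset L\}\big/\vol(L)^{r\pm1}.
\]
These quantities are invariant under $\mathrm{GL}_r(E)$.

\begin{lemma}\label{sigma}
We have $\sigma^\pm(L)\leq(I_-\Delta_\p^{r/2})^{-(r\pm1)/2}$ and $\sigma^-(L)\leq\Delta_\p^{-\ell/2}I_-^{-m}\,|{\textstyle\bigwedge^2_{O_E}}\Theta|$.
\end{lemma}
\begin{proof}
Assume $L_-=O_E^r$. For the first bound, extend scalars to split $E$, reading volumes as absolute values of determinants. Then $E^r=\bigoplus W_i$. Let $L_i=L\cap W_i$, and let $L_i'$ be the projection to $W_i$ of $L\cap(W_1+\dots+W_i)$.

The matrices $T$ are the symmetric or skew tensors in $(L\otimes L)\cap\bigoplus W_i\otimes W_i$. Filter them by their last nonzero block. The $i$-th graded piece lies in $L_i\otimes L'_i$. In a basis of $L'_i$ in which $L_i$ has elementary divisors $\pi_a$, its $(a,b)$ entry is divisible by $\pi_a$ and by $\pi_b$. So its volume is at most $(\vol L_i\cdot\vol L_i')^{(r\pm1)/2}$.

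Now $\prod\vol L_i'=\vol L=I_-\Delta_\p^{-r/2}$. The module $\bigoplus L_i$ is $O_E$-stable, so it lies in the extension of $L_-$. Hence the coordinates of $L_i$ lie in the $i$-th conjugate of the different, and $\prod\vol L_i\leq\Delta_\p^{-r}$. This gives the first bound.

For the second, write $L_+=\bigoplus\pi_a^{-1}O_E$. Since $T$ is $E$-linear, it maps $L_+^\vee$ into $L_-$. So its $(a,b)$ entry lies in $\gcd(\pi_a,\pi_b)^{-1}$ times the different, and the different has volume $\Delta_\p^{-3/2}$.
\end{proof}

\begin{lemma}\label{Z}
For good $\p$ we have $Z_\p\ll q^{-9/8}$ if $\Delta_\p=1$, and $Z_\p\ll\Delta_\p^{-(t-1)\ell/2}$ in general. For bad $\p$ we have $Z_\p\ll1$. The constants do not depend on $k'$.
\end{lemma}
\begin{proof}
A point $y$ is a $\mathrm{GL}_r(E)$-orbit of injections $\iota:E^r\to V_\p$ that pull $f$ back to a form $\mathrm{Tr}({}^tw\,b\,w')$, with $b\in M_r(E)$ symmetric and invertible. Put $L=\iota^{-1}\Lambda_\p$. Its discriminant has norm $D=[b^{-1}L^\vee:L]=|\Nm\det b|^{-1}\vol(L)^{-2}$. The Lie algebra of $J$ consists of the operators $Tb$ with $T$ skew. Such an operator preserves $\Lambda_\p$ exactly when $TL^\vee\subset L$. Therefore
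\begin{equation}\label{hp}
h_\p(y)=D^{m/2}/\sigma^-(L).
\end{equation}
By Lemma \ref{sigma}, $h_\p=1$ if and only if $D=I_-=\Delta_\p=1$.

Let $d\iota/dB$ be the fibre measure of the map taking a $k_\p$-linear $\iota$ to its Gram matrix $B$. A change of variables shows that $|\Nm\det b|^{-(u+r)/2}(d\iota/dB)\,db$ is $\mathrm{GL}_r(E)$-invariant. Its quotient is the invariant measure on $\mathcal Y(k_\p)$. The ratio of the two underlying algebraic volume forms is a fixed algebraic number, so the normalizations agree at good primes.

We normalize $\iota$ by $L_-=O_E^r$. This determines it up to $\mathrm{GL}_r(O_E)$, which has volume $\gg\Delta_\p^{-r^2/2}$. The Gram map is smooth on primitive embeddings $L\to\Lambda_\p$, so they have fibre measure $\ll\vol(L)^{1-u}$. The $b$ that are integral on $L$ have volume $\sigma^+(L^\vee)\vol(L)^{-r-1}$. Using \eqref{hp}, we get
\[
Z_\p\ll\Delta_\p^{r^2/2}\sum_L\sigma^+(L^\vee)\,\sigma^-(L)^t\,\sup_bD^{-(dr-r-1/4)/2}.
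\]
Lemma \ref{sigma} gives $\sigma^+(L^\vee)\leq(I_+\Delta_\p^{r/2})^{-(r+1)/2}$. In every term the powers of $\Delta_\p$ combine to $\Delta_\p^{-(t-1)\ell/2}$, and we omit this factor from now on.

The term $L=L_-$ is at most $1$. If $\Delta_\p=1$, then $h_\p>1$ forces $D\geq q$, and this term is at most $q^{-11/8}$.

There are $\ll q^{dr-1}$ lattices with $I_-=q$. For them $\Theta$ is cyclic and $I_+\geq q$. By the second bound of Lemma \ref{sigma}, they contribute $\ll q^{dr-1-(r+1)/2-mt}\leq q^{-2}$.

The remaining lattices have $|\Theta|\geq q^3$. The form pairs $L_-$ with $L_+$ integrally, so $I_-I_+\leq I_-^2D$. As also $D\geq1$, the supremum is at most $(I_-/I_+)^{(dr-2)/4}$. Bound $\sigma^-(L)^{t-1}$ by the first inequality of Lemma \ref{sigma} and the remaining factor $\sigma^-(L)$ by the second. The term of $L$ is then at most
\[
|{\textstyle\bigwedge^2}\Theta|\cdot|\Theta|^{-dr/4-r/2+1/8}.
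\]

Put $\lambda_i=\dim\p^{i-1}\Theta/\p^i\Theta\leq dr$ and $\lambda=\sum\lambda_i$. There are $\lambda^{O(1)}$ isomorphism types of $\Theta$ with a given $\lambda$. Each type arises from $\ll|\Theta|^r/|\mathrm{End}_{O_E}\Theta|$ modules $L_+$. By Birkhoff's formula, each $L_+$ gives $\ll\lambda^{O(1)}q^{\sum\lambda_i^2/4}$ lattices $L$. The structure theorem and Cauchy--Schwarz give
\[
|\mathrm{End}_{O_E}\Theta|=|\Theta|\,|{\textstyle\bigwedge^2}\Theta|^2\geq q^{\sum\lambda_i^2/d}.
\]
So the lattices with a given $\lambda$ contribute at most $\lambda^{O(1)}$ times $q$ to the power
\[
\Big(\frac14-\frac1{2d}\Big)\sum_i\lambda_i(\lambda_i-dr)-\frac{3\lambda}8\leq-\frac{3\lambda}8.
\]
Summing over $\lambda\geq3$ proves the bounds for good $\p$.

For bad $\p$ there are finitely many possibilities for $E$. Take a smooth compactification of $\mathcal Y$, with normal crossing boundary, to which $y\mapsto\mathrm{Lie}\,J$ extends. The integral converges if one linear inequality in $t$ holds for each geometric boundary component. At a large prime that splits completely in a field of definition of the components, these inequalities are also necessary. They therefore hold by the good case.
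\end{proof}

\subsection{Counting the submanifolds}
We may take $\Gamma=G'(k)\cap K'$ neat, with $K'_\p=\SO(\Lambda_\p)$ at good primes. As in \S3, the stabilizer of the plane attached to $y$ is $\Gamma\cap J(k)$. Fix $k'$, with relative discriminant of norm $\Delta$, and let $c'$ be the order of the $2$-torsion of its class group. Let $\Sigma(y)$ consist of the bad primes and those with $h_\p(y)>1$. It contains the ramified primes. We fix $\Sigma=\Sigma(y)$, and let $C$ denote various constants.

\emph{A lower bound for the volume.} For $\p\in\Sigma$ we have $\vol(J(k_\p)\cap K'_\p)\leq C/h_\p$. Indeed, for good $\p$ the Cayley transform shows that the first congruence subgroup has volume $q^{-\dim J}/h_\p$. The reduction lies in a variety of dimension $\dim J$ and bounded degree. For bad $\p$ we use the exponential map. Outside $\Sigma$ the group is that of a unimodular lattice, so its spinor norms contain the units. By strong approximation the class number of $J$ is then at most $c'C^{|\Sigma|}$. Hence
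\begin{equation}\label{lower}
\vol(S)\gg h(J)\big/\big(c'C^{|\Sigma|}\big).
\end{equation}

\emph{The number of rational orbits.} By Witt's theorem, the $G'(k)$-orbit of $y$ is determined, up to two choices, by the isometry class of $W$ over $k'$. The discriminants of two such spaces differ by a square class with even valuations outside $\Sigma$, and the discriminant determines the local classes there. The Hasse principle holds, up to a bounded factor in the quaternionic case \cite[Chapter 10]{Sch}. So at most $c'C^{|\Sigma|}$ orbits occur.

\emph{The total volume in one orbit.} Put $J'=J\times\SO(U)$. The $\Gamma$-orbits in $G'(k)/J'(k)$ lying in one $K'$-orbit of $G'(\A_f)/J'(\A_f)$ inject into a class set of $J'$. So their total covolume is at most $\vol(J'(k)\backslash J'(\A))/\vol(K')$ times the measure of that $K'$-orbit.

For $\p\notin\Sigma$, the condition $h_\p=1$ singles out one $K'_\p$-orbit, since unimodular lattices in a given space are properly isometric. At these primes we renormalize the measure so that $J'(O_\p)$ has volume $1$. Then $\vol(J'(k)\backslash J'(\A))\ll\prod_{\p\in\Sigma}Cq^\epsilon$, where $q^\epsilon$ accounts for a value $L(1,\chi)$ when $u=2$. The map $G'(k_\p)/J'(k_\p)\to\mathcal Y(k_\p)$ has fibres of bounded size. So the submanifolds in one rational orbit satisfy
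\[
\sum\vol(S)\,h(J)^{-t}\ll\prod_{\p\in\Sigma}Cq^\epsilon Z_\p .
\]

Combining these three estimates and summing over $\Sigma$ by Lemma \ref{Z}, we obtain
\[
\sum_{S\text{ with field }k'}\vol(S)^{1-t}\ll(c')^{t+1}\Delta^{\epsilon-(t-1)\ell/2}.
\]
We have $c'\ll\Delta^{1/2+\epsilon}$, and there are $\ll Y^{(d+2)/4}$ fields with $\Delta\leq Y$ \cite{Schm}. So the sum over $k'$ converges if
\[
\tfrac12(t-1)(\ell-1)-1>\tfrac14(d+2).
\]
For $r\geq4$ the left side exceeds $\frac52(d-1)-1$, which suffices. For $r=3$ it is at least $\frac32d-\frac{17}8$, which suffices when $d\geq3$. If $(r,d)=(3,2)$, genus theory gives $c'\ll\Delta^\epsilon$, and $(t-1)\ell/2>1$. This proves Theorem \ref{weil}.

\section{Proofs of the main theorems}
Let $\Gamma$ be of simplest type. Start with a congruence group $\Gamma_1\subset G(k)$, and let $\Gamma''$ be the normal core of $\Gamma\cap\Gamma_1$ in $\Gamma_1$. Choose $K$ normalized by $\Gamma$ inside the closure of $\Gamma''$ in $G(\A_f)$. Then $\Gamma'=\Gamma''\cap\Gamma_0$ is normal in $\Gamma_0$ and dense in $K$, and $\bar\Gamma=\Gamma\Gamma_0$.

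By Proposition \ref{cong} and Theorem \ref{weil}, Theorem \ref{main}(1) holds for $\bar M$, and almost all submanifolds of $\bar M$ are subform submanifolds. This part also holds for $n=3$.

By Theorem \ref{onto}, outside a negligible set we have $\Gamma'\Gamma_W=\Gamma_0$, and so $\Gamma\,\Gamma_W=\bar\Gamma$. The $\bar\Gamma$-orbit of such a $W$ is a single $\Gamma$-orbit. With the last assertion of Proposition \ref{cong}, this proves Theorem \ref{irr}.

By Lemma \ref{special}, the preimage of almost every $S\subset\bar M$ has volume $[\bar\Gamma:\Gamma]\vol(S)$. Each remaining $S$ has boundedly many lifts, none smaller than $S$. This proves Theorem \ref{main}(1) for $M$, with $c_m(M)=[\bar\Gamma:\Gamma]^{-(n-m+1)/m}c_m(\bar M)$.

Finally let $m$ be even. If $M$ is arithmetic but not of simplest type, Theorem \ref{main}(2) follows from Lemma \ref{class} and Theorem \ref{weil}. So every arithmetic orbifold of dimension $n\geq3$ satisfies $\xi_m(X)\ll X^{(n-m+1)/m}$. We extend this bound to all $M$ by induction on $n$.

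If $M$ is not arithmetic, then by \cite{BFMS} every submanifold lies in one of finitely many maximal ones $M_i$, of dimension at most $n-1$. The lifts of $M_i$ to $\mathbb H^n$ are locally finite, and every $m$-plane meets a $\Gamma$-translate of a fixed compact set. So boundedly many lifts contain a given plane, and volumes measured in $M_i$ and in $M$ are comparable. The induction hypothesis gives $\xi_m(X)\ll X^{(n-m)/m}$. This completes the induction and the proof of Theorem \ref{main}.

\end{document}
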